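\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Exa}[The]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability from rotating tangents]{Characterizations of $k$-rectifiability by rotating tangents in homogeneous groups}
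\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set of finite $\cH^k$ measure in a homogeneous group is known to be $k$-rectifiable when, at almost every point, its tangent measures are the Haar measures of a single horizontal subgroup. We allow the subgroup to change with the scale, and we assume nothing on the lower density. Rectifiability persists when the family of tangent subgroups carries a positive function with $\ph''+\ph<0$ along pencils. This condition is optimal in Euclidean spaces and in Heisenberg groups. We also determine all homogeneous groups in which no condition is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subset of a metric space is $k$-rectifiable if countably many Lipschitz images of subsets of $\R^k$ cover $\cH^k$-almost all of it. A basic problem is to recognize this property from the blow-ups of the set.

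In a homogeneous group $\G$, the expected blow-ups are the $k$-dimensional horizontal subgroups, whose family is denoted by $\cH(\G,k)$. After the work of Mattila, Serapioni and Serra Cassano in Heisenberg groups, \cite{MSSC}, the following was proved by Idu, Magnani and Maiale, \cite[Theorem~1.1]{IMM}. A Borel set $E\subset\G$ with $\cH^k\llcorner E$ locally finite is $k$-rectifiable if and only if for $\cH^k$-a.e.\ $p\in E$ there is $\T_p\in\cH(\G,k)$ with
\begin{equation}\label{eq:IMM}
\Tan(\cH^k\llcorner E,p)=\{\lambda\,\cH^k\llcorner\T_p:0<\lambda<\infty\}.
\end{equation}
They also showed that this is equivalent to the a.e.\ existence of a horizontal approximate tangent group, and to the a.e.\ convergence to $\cH^k\llcorner \T_p$ of the blow-ups normalized by $r^{-k}$. No lower density bound is assumed, but the subgroup $\T_p$ must be the same at all scales. Criteria of the same type were later found by Mattila in the parabolic space, \cite{MatP}, and by Idu in low codimension, \cite{Idu1,Idu2}.

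The Marstrand--Mattila criterion, \cite[Theorem~16.7]{Mat}, makes the opposite compromise: the tangent plane may rotate, but the lower density must be positive. It was extended to Carnot groups by Antonelli and Merlo, \cite{AM}, and to metric spaces by Bate, \cite{Bate}. An example of Preiss, \cite[5.9]{Pre}, shows that the density assumption cannot simply be dropped, already in the Euclidean setting.

Here we ask how much rotation can be allowed when nothing is known about the lower density. Given a Radon measure $\mu$, we call $p$ a \emph{flat point} if $\Tan(\mu,p)$ is nonempty and all its elements have the form $\lambda\cH^k\llcorner\T$ with $\T\in\cH(\G,k)$. The subgroups that occur form a continuum, that is, a compact connected set, denoted by $K_p$.

Let $\Gr$ be the Grassmannian of all $k$-dimensional subspaces of the first layer $H^1$ of $\G$, which is equipped with a scalar product. A \emph{pencil} through $\T\in\Gr$ is a closed curve
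\begin{equation}\label{eq:pencil}
\T_s=W\oplus\R(\cos s\,X+\sin s\,Y),
\end{equation}
where $X\in\T$ and $Y\in H^1$ are unit vectors, $Y\perp\T$ and $W=\T\cap X^\perp$.

\begin{Def}\label{d:main}
A compact set $K\subset\Gr$ is \emph{subcritical} if there is a smooth function $\ph$ on $\Gr$ such that, for every $\T\in K$ and every pencil through $\T$,
\begin{equation}\label{eq:sub}
\ph(\T)>0\qquad\text{and}\qquad \frac{d^2}{ds^2}\Big|_{s=0}\ph(\T_s)+\ph(\T)<0 .
\end{equation}
A subgroup $\T\in\cH(\G,k)$ is \emph{rigid} if no $\V\in\cH(\G,k)$ satisfies $\dim(\T\cap\V)=k-1$.
\end{Def}

We abbreviate the last expression in \eqref{eq:sub} as $\ph''+\ph$. Every singleton is subcritical, so condition (ii) of our main result is weaker than \eqref{eq:IMM} at each point.

\begin{The}\label{t:main}
Let $\G$ be a homogeneous group, let $k\ge1$ be such that $\cH(\G,k)\ne\emptyset$, and let $E\subset\G$ be a Borel set such that $\cH^k\llcorner E$ is locally finite. The following are equivalent.
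\begin{enumerate}[label=(\roman*)]
\item $E$ is $k$-rectifiable.
\item $\cH^k$-a.e.\ $p\in E$ is a flat point of $\cH^k\llcorner E$, and $K_p$ either is subcritical or contains a rigid subgroup.
\end{enumerate}
\end{The}

The next theorem shows that these conditions are sharp.

\begin{The}\label{t:sharp}
Let $K\subset\cH(\G,k)$ and assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item $K$ is a continuum that is not subcritical, and either $[H^1,H^1]=\{0\}$, or $\G$ is a Heisenberg group, or $k=1$.
\item $K$ is a pencil, and $\G$ is arbitrary.
\end{enumerate}
Then there is a purely $k$-unrectifiable Borel set $E\subset\G$, with $0<\cH^k(E)<\infty$, such that $\cH^k$-a.e.\ $p\in E$ is a flat point of $\cH^k\llcorner E$ with $K_p=K$.
\end{The}

Thus, in Euclidean spaces and in Heisenberg groups, the sets that occur as $K_p$ on a set of positive measure are exactly the singletons and the continua that are not subcritical. In every group, a subgroup that is not rigid lies on a pencil contained in $\cH(\G,k)$, so no larger class can replace the rigid subgroups in Theorem~\ref{t:main}.

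Let us say that a compact set $K\subset\cH(\G,k)$ \emph{forces rectifiability} if a set $E$ as in Theorem~\ref{t:main} is $k$-rectifiable whenever a.e.\ $p\in E$ is flat with $K_p\subset K$.

\begin{Cor}\label{c:main}
\mbox{}
\begin{enumerate}
\item If $[H^1,H^1]=\{0\}$, or $\G$ is a Heisenberg group, or $k=1$, then $K$ forces rectifiability if and only if it is subcritical.
\item In any homogeneous group, $\cH(\G,k)$ forces rectifiability if and only if all its elements are rigid.
\end{enumerate}
\end{Cor}

Part (2) determines the pairs $(\G,k)$ for which the Marstrand--Mattila criterion holds with no lower density assumption. They include every complex graded group, with $k$ the largest dimension of a horizontal subgroup. Part (1) appears to be new also in $\R^n$. It applies to the family of all complex subspaces of a given dimension of $\mathbb C^n$, and to the special Lagrangian subgroups of $\mathbb H^n$, $n\ge2$. These families cover the whole first layer, so they are beyond the reach of the cone criteria of \cite[3.3.6]{Fed} and \cite[Section~4]{IMM}. We do not know whether subcriticality is necessary in (1) for all the remaining groups.

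Both alternatives of Theorem~\ref{t:main} rest on one construction, modeled on those of David and Semmes, \cite{DS}, and L\'eger, \cite{Leg}. We stop when the approximating plane has turned by a small angle, and we approximate the set by a graph down to the stopping scales. In the subcritical case, the function $\ph$ defines an anisotropic area that strictly decreases when the graph tilts, by the Fourier argument of Van Hove, \cite{VH}. This is impossible at a scale where the density with respect to that area is almost maximal. In the rigid case, the second layer of the group forces the graph to almost solve an elliptic system. The link between ellipticity and the absence of rank-one connections comes from the theory of differential inclusions, see \v Sver\'ak, \cite{Sve}. For Theorem~\ref{t:sharp} we combine laminates, as in \cite{MS}, with a duality between martingales and concave functions in the manner of Burkholder, \cite{Bur}.

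Section~\ref{basic} fixes the notation and gives examples. Section~\ref{technical} contains the construction of the graph and the elliptic estimate. In Section~\ref{unique} we prove two uniqueness theorems for flat tangents, and in Section~\ref{examples} we construct measures with prescribed tangents. The results stated above are deduced in Section~\ref{main}.

\section{Basic notions}\label{basic}

\subsection{Homogeneous groups and tangent measures}
We identify $\G$ with its graded Lie algebra $H^1\oplus\cdots\oplus H^\iota$, where $[H^i,H^j]\subset H^{i+j}$ and $H^j=\{0\}$ for $j>\iota$. The product $xy=x+y+\frac12[x,y]+\cdots$ is given by the Baker--Campbell--Hausdorff formula, and the dilation $\delta_r$ multiplies $H^j$ by $r^j$. We fix a left invariant distance $d$ that is homogeneous under dilations, with open balls $B(p,r)$ and Hausdorff measure $\cH^k$. We also fix a scalar product, with norm $|\cdot|$ and balls $B_E(z,r)$.

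The set $\cH(\G,k)$ consists of those $\V\in\Gr$ with $[\V,\V]=\{0\}$. On $\Gr$ we use the distance $|\V-\T|$, defined as the operator norm of the difference of the orthogonal projections. The Euclidean Lebesgue measure on $\V$ is denoted by $\cL_\V$. For horizontal $\V$, it is a positive multiple of $\cH^k\llcorner\V$. The map $\pi_\T:\G\to\T$ takes the component in $H^1$ and projects it orthogonally onto $\T$. It is a Lipschitz homomorphism that commutes with dilations.

Set $T_{p,r}(q)=\delta_{1/r}(p^{-1}q)$. For a Radon measure $\mu$, the set $\Tan(\mu,p)$ consists of the nonzero weak limits of $c_i(T_{p,r_i})_\#\mu$, with $c_i>0$ and $r_i\to0$. Weak convergence is metrized by
\[
\dd(\nu,\nu')=\sum_{n\ge1}2^{-n}\min\Big\{1,\ \sup_\psi\int\psi\,d(\nu-\nu')\Big\},
\]
where in the $n$-th term $\psi$ ranges over the $1$-Lipschitz functions supported in $B(0,n)$. The lower and upper limits of $r^{-k}\mu(B(p,r))$ as $r\to0$ are denoted by $\Theta_*^k(\mu,p)$ and $\Theta^{*k}(\mu,p)$. Measures are regarded as outer measures, and the sets called $Z$ below need not be measurable.

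\subsection{Pencils in the horizontal Grassmannian}
If $k=\dim H^1$, then $\Gr$ is a point and there is nothing to add to \cite{IMM}. We therefore assume $k<\dim H^1$.

Let $\T\in\cH(\G,k)$, consider the pencil \eqref{eq:pencil}, and let $e_2,\dots,e_k$ be an orthonormal basis of $W$. If $\sum_b|[Y,e_b]|^2=0$, then the whole pencil lies in $\cH(\G,k)$, and we call it \emph{horizontal}. Otherwise $\T$ is its only horizontal element. Let $\kappa(\T)^2$ be the minimum of this sum over all pencils through $\T$. Then $\kappa$ is continuous, and $\T$ is rigid exactly when $\kappa(\T)>0$.

\begin{Lem}\label{l:sub}
Let $K\subset\cH(\G,k)$ be compact. Each of the following implies that $K$ is subcritical.
\begin{enumerate}
\item Some smooth $\ph$ is positive on $K$ and satisfies $\ph''+\ph\le0$ at the points of $K$, along all horizontal pencils.
\item Every connected component of $K$ is subcritical.
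\end{enumerate}
\end{Lem}

\begin{proof}
(1) Subtracting a small constant from $\ph$ makes the inequality strict. Let $P(\V)=\sum_{a<b}|[e_a,e_b]|^2$, where $(e_a)$ is an orthonormal basis of $\V$. This smooth function vanishes on $K$, and $P(\T_s)=\sin^2s\sum_b|[Y,e_b]|^2$ for $\T\in K$. Hence $P''\ge0$, with equality only along horizontal pencils. By compactness, $\ph-NP$ satisfies \eqref{eq:sub} for large $N$.

(2) Condition \eqref{eq:sub} is open in $\T$. Hence each component lies in a subcritical subset of $K$ that is relatively open and closed. So $K$ is a finite disjoint union of subcritical compact sets, and we glue their functions by cut-offs.
\end{proof}

\begin{Exa}\label{e:cal}
Suppose that a $k$-covector $\Omega$ on $H^1$ vanishes on no element of $K$. Let $\ph(\V)=|\Omega(e_1,\dots,e_k)|$ near $K$, with $(e_a)$ an orthonormal basis of $\V$. Then $\ph''+\ph=0$, and subtracting a small constant shows that $K$ is subcritical. This covers singletons and complex subspaces. With $\Omega=\operatorname{Re}(e^{it}dz_1\wedge\dots\wedge dz_n)$, it covers every compact family of Lagrangian subgroups of $\mathbb H^n$ whose phases omit a value modulo $\pi$.
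\end{Exa}

\begin{Exa}
A compact subset of a smooth submanifold $S\subset\Gr$ that is nowhere tangent to a pencil is subcritical: take $\ph=1-N\dist(\cdot,S)^2$ near that subset, with $N$ large. A pencil is never subcritical, as one sees by integrating $\ph''+\ph$ along it.
\end{Exa}

\begin{Exa}
Suppose that $\G$ is a complex graded Lie algebra. The complex span of a horizontal subgroup is then horizontal, so the horizontal subgroups of largest dimension are complex subspaces. Their intersections have even dimension, hence they are all rigid.
\end{Exa}

\section{Technical preliminaries}\label{technical}

\subsection{Flat points}
The first lemma adapts a standard argument from \cite[Section~2]{Pre}.

\begin{Lem}\label{l:flat}
If $p$ is a flat point of $\mu$, there are $\V_{p,r}\in K_p$ and $\theta(p,r)>0$ such that
\begin{equation}\label{eq:flat}
\mu_{p,r}:=\frac{(T_{p,r})_\#\mu}{\theta(p,r)\,r^k}\qquad\text{satisfies}\qquad\lim_{r\to0}\dd(\mu_{p,r},\cL_{\V_{p,r}})=0 .
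\end{equation}
Moreover, $K_p$ is a continuum, and it is the cluster set of the sequence $\V_{p,2^{-j}}$.
\end{Lem}

\begin{proof}
The function $F(r)=\int(1-d(p,q)/r)^+d\mu(q)$ is positive and continuous. The ratio $F(2r)/F(r)$ tends to $2^k$ along every sequence of scales that produces a tangent measure. Fix such a sequence $r_i$.

Suppose that the ratio exceeds $2^{k+1}$ at arbitrarily small scales, and let $s_i$ be the largest scale below $r_i$ at which it equals $2^{k+1}$. No subsequence of $s_i$ produces a tangent measure, so $s_i/r_i\to0$. But the ratio is at most $2^{k+1}$ on $[s_i,r_i]$. Hence the measures $(T_{p,s_i})_\#\mu/F(s_i)$ are locally uniformly bounded, and a subsequence converges to a tangent measure. This is a contradiction.

The ratio is thus bounded near $0$, and the continuous curve $r\mapsto(T_{p,r})_\#\mu/F(r)$, $r\le1$, is relatively compact. Its cluster set at $0$ is a continuum, formed by one normalized Haar measure for each element of $K_p$. A nearest point of this set provides $\V_{p,r}$ and $\theta(p,r)$. Dyadic scales suffice because $\cL_\V$ is invariant under dilations, up to a factor.
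\end{proof}

In particular, $\mu(B(p,2r))/\mu(B(p,r))\to2^k$ at flat points. If $\mu$-a.e.\ point is flat, the Lebesgue differentiation theorem therefore holds for $\mu$. For an arbitrary set $Z$ we then have
\begin{equation}\label{eq:dens}
\lim_{r\to0}\frac{\mu(Z\cap B(p,r))}{\mu(B(p,r))}=1\qquad\text{for $\mu$-a.e.\ }p\in Z,
\end{equation}
see \cite[2.8.17, 2.9.8, 2.9.11]{Fed}.

\subsection{Stopping cubes and the approximating graph}
Fix $0<\alpha<1/10$, and a ball $B_0$ centered at $0$ that contains all vectors of $H^1$ of length at most $2\sqrt k$.

\begin{Def}
An \emph{$\ep$-configuration} consists of a Radon measure $\mu$ and a set $Z\ni0$ of flat points, with $\V_{p,r}$ and $\theta(p,r)$ as in Lemma~\ref{l:flat}, such that
\begin{enumerate}
\item $\dd(\mu_{p,r},\cL_{\V_{p,r}})<\ep$ for all $p\in Z$ and $0<r\le1/\ep$;
\item $\diam K_p>2\alpha$ for all $p\in Z$;
\item $\theta(0,1)=1$ and $\mu(Z\cap B_0)\ge\mu(B_0)-\ep$.
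\end{enumerate}
\end{Def}

\begin{Rem}\label{r:conf}
Suppose that $\mu$-a.e.\ point is flat and that $\diam K_p>2\alpha$ on a set of positive measure. Given $\ep>0$, there are $r_0>0$ and a subset $Z$ of positive measure on which the inequality in (1) holds for all $r<r_0$. Let $p_0\in Z$ satisfy \eqref{eq:dens}. For \emph{every} sufficiently small $R$, the measure $\mu_{p_0,R}$ and the set $T_{p_0,R}(Z)$ form an $\ep$-configuration. This rescaling divides all the numbers $\theta(p,r)$ by $\theta(p_0,R)$.
\end{Rem}

We now work in an $\ep$-configuration, with $\ep$ small. Constants $c,C$ do not depend on $\alpha$, on $\ep$ or on the configuration. The symbol $o(1)$ denotes quantities that tend to $0$ with $\ep$, uniformly over configurations, points and scales, when the other parameters are fixed.

\begin{Lem}\label{l:near}
Fix $\Lambda\ge1$. Let $p\in Z$, $r\le\Lambda$ and $\Lambda^{-1}\le t\le\Lambda$. For $q\in Z\cap B(p,\Lambda r)$ we have
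\begin{equation}\label{eq:near}
d(q,p\V_{p,r})=o(1)\,r,\qquad|\V_{q,tr}-\V_{p,r}|=o(1).
\end{equation}
For $y\in p\V_{p,r}\cap B(p,\Lambda r)$ and $0<\rho\le r$ we have
\begin{equation}\label{eq:doub}
\frac{\mu(B(y,tr))}{\mu(B(p,r))}=t^k+o(1),\qquad\frac{\mu(B(p,r))}{\mu(B(p,\rho))}\le C\Big(\frac r\rho\Big)^{k+1/4}.
\end{equation}
\end{Lem}

\begin{proof}
The measure $\mu_{q,tr}$ is a multiple of $(T_{x,t})_\#\mu_{p,r}$, where $x=T_{p,r}(q)$. Along any sequence with $\ep\to0$, we may assume that $x$ and $t$ converge, that $\V_{p,r}\to\V$ and that $\V_{q,tr}\to\V'$. In the limit, $\cL_{\V'}$ is a multiple of $(T_{x,t})_\#\cL_\V$. Comparing supports gives $x\in\V$ and $\V'=\V$, which proves \eqref{eq:near}. The first part of \eqref{eq:doub} follows by the same compactness argument, since spheres centered on $\V$ are $\cL_\V$-null. Iterating it with $y=p$ and $t=1/2$ gives the second part.
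\end{proof}

Set $\T=\V_{0,1}$ and $v=\pi_\T$. We identify $\T$ with $\R^k$ by an orthonormal basis $e_1,\dots,e_k$, and we write $\T^\perp$ for its orthogonal complement in $H^1$. Let
\[
Q_0=[0,1)^k,\qquad Z_0=Z\cap B_0\cap v^{-1}(Q_0).
\]
Since $\mu$ is $\ep$-close to $\cL_\T$, condition (3) gives $\mu(Z_0)\ge1-o(1)$.

The \emph{stopping cubes} are the maximal dyadic cubes $Q\subset Q_0$, of side $\ell_Q$, for which there is $p_Q\in Z_0$ with
\[
v(p_Q)\in Q,\qquad|\V_{p_Q,\ell_Q}-\T|>\alpha .
\]
They are disjoint, and they cover $v(Z_0)$ by condition (2) and Lemma~\ref{l:flat}. We can thus fix a finite family $\cS$ of stopping cubes such that
\begin{equation}\label{eq:total}
\sum_{Q\in\cS}m_Q\ge1-o(1),\qquad\text{where }m_Q=\mu(Z_0\cap v^{-1}(Q)).
\end{equation}

By \eqref{eq:near}, $Q_0$ is not a stopping cube. Maximality and \eqref{eq:near} then give, for any fixed $\Lambda$,
\begin{equation}\label{eq:tilt}
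|\V_{p_Q,r}-\T|\le2\alpha\qquad\text{for }\ell_Q\le r\le\Lambda .
\end{equation}
Hence $\V_{p_Q,\ell_Q}$ is the graph of a linear map $L_Q:\T\to\T^\perp$ with $\alpha\le|L_Q|\le C\alpha$. Next we claim that
\begin{equation}\label{eq:cone}
d(p_Q,q)\le C\big(\ell_Q+|v(p_Q)-v(q)|\big)\qquad\text{for all }q\in Z_0 .
\end{equation}
Indeed, suppose that $r=d(p_Q,q)\ge\ell_Q$. Then $T_{p_Q,r}(q)$ is at distance $1$ from the origin and at distance $o(1)$ from $\V_{p_Q,r}$. By \eqref{eq:tilt}, its image under $v$ has length at least $c$.

In particular, $Z_0\cap v^{-1}(Q)\subset B(p_Q,C\ell_Q)$. Comparing $\mu_{p_Q,\ell_Q}$ with the Lebesgue measure on the graph of $L_Q$, we get
\begin{equation}\label{eq:mass}
m_Q\le\big(J(L_Q)+o(1)\big)\,\theta(p_Q,\ell_Q)\,\ell_Q^k,\qquad J(L)=\sqrt{\det(I+L^*L)} .
\end{equation}

Let $\Delta=B_E(0,\sqrt k+2)\subset\T$, and consider the positive $1$-Lipschitz function
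\[
D(z)=\min_{Q\in\cS}\big(\ell_Q+|z-v(p_Q)|\big).
\]
Choose finitely many $z_i\in\overline\Delta$ such that, with $r_i=D(z_i)$, the balls $B_E(z_i,r_i/40)$ are disjoint and the balls $B_E(z_i,r_i/8)$ cover $\overline\Delta$. On $\Delta_i=B_E(z_i,r_i/4)$ the function $D$ is comparable to $r_i$, so the balls $\Delta_i$ have bounded overlap. Take a smooth partition of unity $\psi_i$ on $\Delta$ subordinate to them, with $|d\psi_i|\le C/r_i$. Let $p_i=p_Q$ for a cube $Q$ that realizes the minimum at $z_i$, and set $\V_i=\V_{p_i,r_i}$. Then $|\V_i-\T|\le2\alpha$, and \eqref{eq:cone} gives
\begin{equation}\label{eq:cone2}
d(p_i,q)\le C\big(r_i+|z_i-v(q)|\big)\qquad\text{for all }q\in Z_0 .
\end{equation}

\begin{Lem}\label{l:graph}
There are a smooth map $w:\Delta\to\T^\perp$ and a smooth $H^2$-valued $1$-form $\omega$ on $\Delta$ with the following properties.
\begin{enumerate}
\item $|w|=o(1)$, $|dw|\le C\alpha$, and $|\omega|\le o(1)\,r_i$ on $\Delta_i\cap\Delta$.
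\item The map $u(z)=z+w(z)$ satisfies
\begin{equation}\label{eq:MC}
\partial_a\omega_b-\partial_b\omega_a=-[\partial_au,\partial_bu],\qquad 1\le a,b\le k.
\end{equation}
\item Fix $\eta\in(0,1)$. If $z\in Q\in\cS$ and $\dist(z,\partial Q)\ge\eta\ell_Q$, then $|dw(z)-L_Q|=o(1)$.
\end{enumerate}
\end{Lem}

\begin{proof}
We work in the quotient of $\G$ by $H^3\oplus\cdots\oplus H^\iota$. There left translations and dilations are affine maps, so they commute with convex combinations. Let $F_i:\T\to H^1\oplus H^2$ be the affine parametrization of the image of $p_i\V_i$ such that $v\circ F_i$ is the identity. Define
\[
F=(u,\tau)=\sum_i\psi_iF_i,\qquad w(z)=u(z)-z,\qquad\omega=d\tau-\tfrac12[u,du].
\]
Then \eqref{eq:MC} holds. The form $\omega$ does not change when $F$ is left translated, and it is multiplied by $r^2$ when $F$ is composed with $\delta_r$.

If $\Delta_j$ meets $\Delta_i$, then $r_j$ is comparable to $r_i$, and $d(p_i,p_j)\le Cr_i$ by \eqref{eq:cone2}. Apply $T_{p_i,r_i}$ in the target and $z\mapsto(z-v(p_i))/r_i$ in the domain. Then $F_i$ becomes the linear map $z\mapsto(z+L_iz,0)$, where $\V_i$ is the graph of $L_i$. By \eqref{eq:near}, each such $F_j$ becomes an affine map whose coefficients differ from those of $F_i$ by $o(1)$. So the rescaled $F$ is $o(1)$-close to this linear map, in the $C^1$ norm on the rescaled $\Delta_i\cap\Delta$. Since $[\V_i,\V_i]=\{0\}$, the form associated with the linear map vanishes. Scaling back, on $\Delta_i\cap\Delta$ we obtain
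\[
|\omega|\le o(1)\,r_i,\qquad|dw-L_i|=o(1),\qquad|w|\le Cd(p_i,\T)+C|L_i|r_i+o(1).
\]
By \eqref{eq:near} we have $d(p_i,\T)=o(1)$, and $|L_i|=o(1)$ when $r_i$ exceeds any fixed positive number. Hence $|L_i|r_i=o(1)$, and (1) follows.

For $z$ as in (3) we have $\eta\ell_Q\le D(z)\le C\ell_Q$, because $v(p_{Q'})\notin Q$ for $Q'\ne Q$. If $z\in\Delta_i$, then $c\eta\ell_Q\le r_i\le C\ell_Q$, and $d(p_i,p_Q)\le C\ell_Q$ by \eqref{eq:cone2}. Now \eqref{eq:near} gives $|L_i-L_Q|=o(1)$.
\end{proof}

\subsection{An elliptic estimate}
The following lemma is a Campanato iteration. We fix the exponent $\gamma=k/(k-\frac12)>1$, and we write $\|g\|_{z,r}$ for the $L^\gamma$ norm of $g$ with respect to the normalized Lebesgue measure of $B_E(z,r)\subset\T$.

\begin{Lem}\label{l:ell}
For each $\kappa_0>0$ there are $\alpha_1,C>0$ with the following property. Let $\T\in\cH(\G,k)$ with $\kappa(\T)\ge\kappa_0$. Let $w:B_E(z,1)\to\T^\perp$ and $\omega$ be smooth and bounded, with $|dw|\le\alpha_1$, and assume \eqref{eq:MC}. Then, for $0<\rho\le1$,
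\[
\frac1\rho\min_{y\in\T^\perp}\|w-y\|_{z,\rho}\le C\sup|w|+C\sum_{r=2^{-j}\in[\rho,1]}\frac{\|\omega\|_{z,r}}r .
\]
\end{Lem}

\begin{proof}
For $g$ with values in $\T^\perp$, set $(\cD g)_{ab}=[\partial_ag,e_b]+[e_a,\partial_bg]$, $a<b$. At the frequency $e_1$, the symbol of $\cD$ sends $Y$ to $([Y,e_b])_{b\ge2}$, which has length at least $\kappa_0|Y|$. By a change of orthonormal basis, the same bound holds at every unit frequency. So $\cD^*\cD$ is an elliptic operator with constant coefficients.

Let $A_r$ be the affine map that minimizes $\|w-A_r\|_{z,r}$, and set $e(r)=r^{-1}\|w-A_r\|_{z,r}$. Comparison with a constant shows that $|dA_r|\le C\alpha_1$. Put $g=w-A_r$. Expanding \eqref{eq:MC}, we find that $\cD g+d\sigma$ is constant, where
\[
\sigma=\omega+[g,dA_r]+\tfrac12[g,dg],\qquad|\sigma|\le|\omega|+C\alpha_1|g| .
\]
Define $g_1=-(\cD^*\cD)^{-1}\cD^*d(\sigma\mathbf 1_{B_E(z,r)})$. The Fourier multiplier in this formula is homogeneous of degree zero and smooth away from the origin. By Mikhlin's theorem, $\|g_1\|_{z,r}\le C\|\sigma\|_{z,r}$. The map $g-g_1$ is annihilated by $\cD^*\cD$ on $B_E(z,r)$, so its second derivatives on $B_E(z,r/2)$ are bounded by $Cr^{-2}\|g-g_1\|_{z,r}$. Subtracting its first order Taylor polynomial at $z$, for $t\le1/2$ we get
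\[
e(tr)\le C\big(t+\alpha_1t^{-1-k/\gamma}\big)e(r)+Ct^{-1-k/\gamma}\,r^{-1}\|\omega\|_{z,r}.
\]
Choose first $t=2^{-N}$ and then $\alpha_1$, so that the coefficient of $e(r)$ is at most $1/2$. We have $e(1)+|dA_1|\le C\sup|w|$. Summing over $r=t^j$, we see that $\sum_{t^j\ge\rho}e(t^j)$ is bounded by the right-hand side of the claim. Since $|dA_{tr}-dA_r|\le Ce(r)$, the same bound holds for $|dA_r|+e(r)$, where $r$ is the smallest power of $t$ with $r\ge\rho$. This implies the claim.
\end{proof}

\section{Uniqueness of flat tangents}\label{unique}

In this section $\mu$ is a Radon measure on $\G$ such that $\mu$-a.e.\ point is flat.

\begin{The}\label{t:sub}
The set $K_p$ is a singleton for $\mu$-a.e.\ $p$ such that $K_p$ is subcritical and $0<\Theta^{*k}(\mu,p)<\infty$.
\end{The}

\begin{proof}
Suppose the contrary. In Definition~\ref{d:main} it suffices to use a countable family of functions that is dense in the $C^2$ norm. We can thus find a single $\ph$, a number $a>0$ and a set of positive measure on which $0<\Theta^{*k}(\mu,p)<\infty$, $\diam K_p>a$ and
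\[
\ph\ge a,\qquad\ph''+\ph\le-a\qquad\text{at all points of }K_p .
\]
Let $\alpha<a/2$ be small, depending on $\ph$ and $a$, and let $\ep>0$.

\emph{Step 1: a scale of almost maximal density.} On our set, the number
\[
\lambda(p)=\limsup_{r\to0}\frac{\theta(p,r)}{\ph(\V_{p,r})}
\]
is positive and finite. Hence there are $\lambda,r_0>0$ and a subset of positive measure on which $\lambda(p)>\lambda$ and $\theta(p,r)\le(1+\ep)\lambda\,\ph(\V_{p,r})$ for all $r<r_0$. We apply Remark~\ref{r:conf} to this subset, choosing $R$ with $\theta(p_0,R)>\lambda\,\ph(\V_{p_0,R})$. We obtain an $\ep$-configuration in which
\begin{equation}\label{eq:max}
\theta(p,r)\le(1+\ep)\frac{\ph(\V_{p,r})}{\ph(\T)}\qquad\text{for }p\in Z,\ r\le1 .
\end{equation}
For linear $L:\T\to\T^\perp$, put $\Phi(L)=\ph(\operatorname{graph}L)J(L)$. Combining \eqref{eq:total}, \eqref{eq:mass} and \eqref{eq:max}, we get
\begin{equation}\label{eq:lower}
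\sum_{Q\in\cS}\Phi(L_Q)\,\ell_Q^k\ge\Phi(0)-o(1).
\end{equation}

\emph{Step 2: tilting decreases the area.} Let $L=Y\otimes X$, with unit vectors $X\in\T$ and $Y\in\T^\perp$. In the notation \eqref{eq:pencil},
\begin{equation}\label{eq:second}
\Phi(tL)=\sqrt{1+t^2}\,\ph(\T_{\arctan t}),\qquad D^2\Phi(0)(L,L)=\ph''+\ph .
\end{equation}
The last quantity is at most $-a$. Let $g:\T\to\T^\perp$ be smooth and supported in the interior of $Q_0$. At each frequency, the real and imaginary parts of the Fourier transform of $dg$ have rank at most one. Plancherel's theorem then gives $\int D^2\Phi(0)(dg,dg)\le-a\int|dg|^2$. We also have $\int dg=0$. If $|dg|\le C\alpha$ and $\alpha$ is small, Taylor's formula yields $\Phi(dg)>0$ and
\begin{equation}\label{eq:garding}
\int_{Q_0}\Big(\Phi(dg)+\frac a4|dg|^2\Big)\le\Phi(0).
\end{equation}
The required smallness of $\alpha$ does not depend on $\T$, by compactness of $\Gr$.

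Let $w$ be given by Lemma~\ref{l:graph}. Since $\sup|w|=o(1)$, we can cut $w$ off near $\partial Q_0$ and obtain a map $g$ as above, with $dg=dw$ on $Q_0$ outside a set of measure $o(1)$. So \eqref{eq:garding} holds for $w$, up to an error $o(1)$. Since $\eta$ is arbitrary in Lemma~\ref{l:graph}(3), we have $\int_Q|dw-L_Q|=o(1)\ell_Q^k$ for $Q\in\cS$. The integrand in \eqref{eq:garding} is positive and $|L_Q|\ge\alpha$, therefore
\[
\sum_{Q\in\cS}\Big(\Phi(L_Q)+\frac{a\alpha^2}4\Big)\ell_Q^k\le\Phi(0)+o(1).
\]
Together with \eqref{eq:lower}, this gives $\sum\ell_Q^k=o(1)$. Then \eqref{eq:lower} reads $\Phi(0)\le o(1)$, which contradicts $\Phi(0)\ge a$ for small $\ep$.
\end{proof}

The second uniqueness theorem needs no density assumption of any kind.

\begin{The}\label{t:rigid}
The set $K_p$ is a singleton for $\mu$-a.e.\ $p$ such that $K_p$ contains a rigid subgroup.
\end{The}

\begin{proof}
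Otherwise there are $\kappa_0,\alpha>0$ and a set of positive measure on which $\max_{K_p}\kappa>\kappa_0$ and $\diam K_p>2\alpha$. We decrease $\alpha$ so that the bound $C\alpha$ of Lemma~\ref{l:graph} is below the number $\alpha_1$ of Lemma~\ref{l:ell}. For each $\ep$, Remark~\ref{r:conf} with a suitable $R$ provides an $\ep$-configuration with $\kappa(\T)>\kappa_0$.

Let $z_Q$ be the center of $Q\in\cS$ and let $\rho=\ell_Q/4$. On $B_E(z_Q,\rho)$ we have $dw=L_Q+o(1)$. Hence the left-hand side in Lemma~\ref{l:ell}, with $z=z_Q$, is at least $c\alpha$. Moreover, $|\omega|\le o(1)\sum_ir_i\mathbf 1_{\Delta_i}$ and $1+k/\gamma=k+1/2$. Absorbing the term $\sup|w|=o(1)$, we obtain
\begin{equation}\label{eq:pot}
\alpha\le o(1)\sum_{r=2^{-j}\in[\ell_Q/4,1]}\ \sum_{i:\,\Delta_i\cap B_E(z_Q,r)\ne\emptyset}\Big(\frac{r_i}r\Big)^{k+1/2}.
\end{equation}
Suppose that the pair $(r,i)$ occurs in this sum. Then $r_i\le Cr$, because $D(z_Q)\le C\ell_Q$. By \eqref{eq:cone2}, we also have $Z_0\cap v^{-1}(Q)\subset B(p_i,Cr)$. So the sum of $m_Q$ over all cubes for which a given pair occurs is at most
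\[
\mu(B(p_i,Cr))\le C(r/r_i)^{k+1/4}\mu(B(p_i,r_i)),
\]
by \eqref{eq:doub}. We multiply \eqref{eq:pot} by $m_Q$, sum over $Q$, and then sum the geometric series in $r$. This gives
\[
\alpha\sum_{Q\in\cS}m_Q\le o(1)\sum_i\mu(B(p_i,r_i)).
\]
To bound the last sum, let $y_i$ be the point of $p_i\V_i$ with $v(y_i)=z_i$. Then $d(p_i,y_i)\le Cr_i$. For small $c$ the balls $B(y_i,cr_i)$ are disjoint, since their images under $v$ are disjoint. By \eqref{eq:doub},
\[
\sum_i\mu(B(p_i,r_i))\le C\sum_i\mu(B(y_i,cr_i))\le C\mu(B(0,C))\le C .
\]
Thus $\sum m_Q=o(1)$, in contradiction with \eqref{eq:total}.
\end{proof}

\section{Measures with prescribed flat tangents}\label{examples}

Throughout this section $K$ is as in Theorem~\ref{t:sharp}, and we fix $\T\in K$. Our aim is the following statement.

\begin{The}\label{t:measure}
There is a finite Radon measure $\mu$ on $\G$ such that $\mu$-a.e.\ point is flat and the set $\{\Theta_*^k(\mu,\cdot)=0\}$ has positive measure. At $\mu$-a.e.\ point $p$ of this set we have $K_p=K$ and $c\le\Theta^{*k}(\mu,p)\le C$, with constants $c,C>0$.
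\end{The}

\subsection{Laminates that gain area}
In case (a) of Theorem~\ref{t:sharp}, let $\cM=\cH(\G,k)$. Let $\Gamma$ be the symplectic group of $H^1$ if $\G$ is a Heisenberg group, and $\Gamma=SL(H^1)$ otherwise. In case (b), let $\cM=K$, and let $\Gamma$ be the special linear group of the plane spanned by the vectors $X,Y$ of \eqref{eq:pencil}, acting trivially on its orthogonal complement.

In all cases $\Gamma$ acts transitively on the compact manifold $\cM$. Its Lie algebra has a basis $N_1,\dots,N_m$ of rank-one maps with $N_i^2=0$. In the symplectic case these are generators of transvections.

We write $\langle\xi\rangle$ for the span of a nonzero simple $k$-vector $\xi$ of $H^1$. Let $U\subset\cM$ be a connected, relatively open set containing $K$. Two simple $k$-vectors $\xi_1,\xi_2$ are \emph{adjacent in $U$} if
\begin{itemize}
\item $\xi_i=X_i\wedge\zeta$ for a common simple $(k-1)$-vector $\zeta$,
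\item their scalar product is positive,
\item $\langle\xi\rangle\in U$ for every $\xi$ in the segment that joins them.
\end{itemize}
A \emph{tree} is a finite rooted binary tree labeled by simple $k$-vectors with span in $U$, such that the two children of each inner vertex are adjacent in $U$ and add up to that vertex. A tree can be multiplied by any nonzero number. Hence it can be grafted onto any leaf that has the same span as its root.

A \emph{loop} is a tree whose root spans $\T$, together with a set of \emph{marked} leaves that also span $\T$. Its \emph{gain} is the sum of the norms of the marked leaves, divided by the norm of the root.

\begin{Lem}\label{l:loop}
For every finite set $F\subset K$ there is a loop with gain greater than $1$ and at least one unmarked leaf, in which each branch from the root to a marked leaf passes through all elements of $F$.
\end{Lem}

\begin{proof}
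Any simple $\xi$ can be written as $X\wedge\zeta$, with the span of $\zeta$ in the kernel of $N_i$. Then $e^{sN_i}\xi=(X+sN_iX)\wedge\zeta$. So, if $\langle\xi\rangle\in U$ and $s$ is small,
\begin{equation}\label{eq:split}
\xi=\tfrac12e^{sN_i}\xi+\tfrac12e^{-sN_i}\xi
\end{equation}
is a tree. The planes $e^{s_1N_1}\cdots e^{s_mN_m}\langle\xi\rangle$, with small $s_i$, fill a neighborhood of $\langle\xi\rangle$ in $\cM$, and these moves can be reversed. Since $U$ is connected, for all $\V,\V'\in U$ there is a tree with root spanning $\V$ and some leaf spanning $\V'$.

Suppose that no loop has gain greater than $1$. For $\langle\xi\rangle\in U$, let $b(\xi)$ be the supremum, over all trees with root $\xi$, of the sum of the norms of the leaves that span $\T$. Then $b(t\xi)=|t|b(\xi)$, and $b(\xi)=|\xi|$ when $\langle\xi\rangle=\T$. By the previous paragraph and grafting, $0<b<\infty$ everywhere. Grafting also gives $b(\xi_1+\xi_2)\ge b(\xi_1)+b(\xi_2)$ for adjacent vectors. Thus $b$ is concave on the segment between adjacent vectors.

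By \eqref{eq:split} we have $b(e^{sN_i}\xi)\le2b(\xi)$ for small $s$, so $b$ is locally bounded. The concave functions $s\mapsto b(e^{sN_i}\xi)$ are then Lipschitz near $0$, locally uniformly in $\xi$. It follows that $b$ is continuous.

Take a smooth probability density $\psi$ on $\Gamma$, with respect to a right Haar measure, supported near the identity. The formula
\[
\ph(\langle\xi\rangle)=\frac1{|\xi|}\int_\Gamma b(g\xi)\psi(g)\,dg
\]
defines a positive function on a neighborhood of $K$ in $\cM$. It is smooth by transitivity of $\Gamma$, and we extend it from a smaller neighborhood to a smooth function on $\Gr$. For a pencil \eqref{eq:pencil} in $\cM$ through a point of $K$, let $\zeta$ span $W$. Along $\xi=(X+tY)\wedge\zeta$ the integral is concave for small $t$. As in \eqref{eq:second}, this means $\ph''+\ph\le0$. In case (a), Lemma~\ref{l:sub}(1) shows that $K$ is subcritical, contrary to our assumption. In case (b), integration along $K$ gives a contradiction.

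So there is a loop with gain greater than $1$. Now start from a vector spanning $\T$ and split it into equal halves. From one half grow a branch that visits all elements of $F$ and returns to $\T$, and mark only its last leaf. Grafting the previous loop onto the marked leaves sufficiently many times makes the gain greater than $1$.
\end{proof}

\subsection{A martingale with small increments}
The norm of the martingale below will be the reciprocal of the density of our measure.

\begin{Lem}\label{l:mart}
There is a martingale $(M_j)_{j\ge0}$ of simple $k$-vectors with $\langle M_j\rangle\in\cM$, with $M_0$ constant, that has the following properties.
\begin{enumerate}
\item Given the past, $M_{j+1}$ either equals $M_j$ or takes two values of the form $X_\pm\wedge\zeta$.
\item $|M_j|\ge1/4$ and $|M_{j+1}-M_j|\le\ep_j|M_j|$, for numbers $\ep_j\le1/2$ that tend to $0$.
\item With probability at most $1/8$, the sequence $M_j$ is eventually constant. Almost surely outside this event, $\liminf|M_j|\le2$, $\limsup|M_j|=\infty$, and the cluster set of $\langle M_j\rangle$ is $K$.
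\end{enumerate}
\end{Lem}

\begin{proof}
We first ignore the bound on the increments. Consider a loop from Lemma~\ref{l:loop}, with gain $g>1$ and root of norm $s$, and let $\delta>0$ be small. Give probability $(1-\delta)|\xi|/(gs)$ to each marked leaf $\xi$, and divide the remaining probability $\delta$ equally among the other leaves. The probability of a vertex is that of the leaves descending from it. Its \emph{value} is its label divided by its probability. The values along a random branch form a martingale that starts at the root.

Let $\delta\to0$. At vertices that lead to a marked leaf, values and probabilities have nonzero limits. All other values tend to infinity. Hence there are $c\in(0,1]$ and $q>0$, depending only on the loop, such that for small $\delta$:
\begin{itemize}
\item all values have norm at least $cs/2$;
\item with probability at least $q$, the branch meets a value of norm at most $2cs$.
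\end{itemize}

At a marked leaf the value has norm $gs/(1-\delta)$. Given $s'\in[1,gs]$, we add one martingale step between positive multiples of this value. It leads to the norm $s'$ with probability $1-\delta$, and to a norm larger than $gs$ otherwise. In the latter event, and at unmarked leaves, we \emph{freeze} the martingale forever. We call this procedure a \emph{round} from $s$ to $s'$.

For $n\ge1$, let $U_n$ be the component containing $K$ of the open $1/n$-neighborhood of $K$ in $\cM$. Take a loop in $U_n$, with $F$ a $1/n$-net of $K$. Let $g_n,c_n,q_n$ be its constants, and put $s_n=1/c_n$. Stage $n$ starts from a vector of norm $s_n$ that spans $\T$, and uses this loop as follows.
\begin{itemize}
\item Play $h_n\ge1$ rounds from $s_n$ to $s_n$, where $(1-q_n)^{h_n}\le2^{-n}$.
\item Play rounds with $s'=g_ns$ until the norm exceeds $\max\{n,s_{n+1}\}$.
\item Play one round with $s'=s_{n+1}$.
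\end{itemize}
We choose the numbers $\delta$ of the rounds so that the total probability of freezing is at most $1/16$. All norms are at least $1/2$. Property (3) follows from the construction and the Borel--Cantelli lemma.

It remains to refine the steps. A step of stage $n$ goes from a value $M$ to one of two vectors that are adjacent in $U_n$. On the segment between them the norm is at least $1/4$, since their scalar product is positive. Take a finite subdivision of this segment that contains $M$ and has mesh at most $1/(8n)$. Replace the step by the nearest-neighbor martingale on this subdivision, absorbed at the endpoints. Run it for a fixed long time, and freeze it if it has not been absorbed.

Each endpoint is reached with at most its original probability. For long enough times, the additional probability of freezing is at most $1/16$ in total. Each stage lasts a bounded number of steps, so (1), (2) and (3) hold.
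\end{proof}

\subsection{From the martingale to a measure}
We first realize one step geometrically. Let $M=\lambda M_++(1-\lambda)M_-$, with $0<\lambda<1$, where $M_\pm=X_\pm\wedge\zeta$ have horizontal spans and $|M_\pm-M|\le\ep|M|$, $\ep\le1/2$. We may take $\zeta$ of unit norm, with span $W$ orthogonal to $X_\pm$. Put $X=\lambda X_++(1-\lambda)X_-$ and $\V=\langle M\rangle$. Then $|X_\pm-X|\le\ep|X|$.

For $h>0$, let $\sigma_h:\R\to\G$ be the curve with $\sigma_h(0)=0$ that follows alternately the left invariant field $X_+$ for time $\lambda h$ and the field $X_-$ for time $(1-\lambda)h$. Its points commute with $W$. Define
\[
S_h:\V\to\G,\qquad S_h(tX+y)=\sigma_h(t)\,y,\quad y\in W .
\]
This map has the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item It is injective and proper, uniformly in $h$. Indeed, $\pi_\V\circ S_h$ is $2$-bi-Lipschitz and fixes $0$.
\item On each slab where $\sigma_h$ follows $X_\pm$, it is a linear map into $\langle M_\pm\rangle$, with Jacobian $|M_\pm|/|M|$, followed by a left translation.
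\item It converges locally uniformly to the identity of $\V$ as $h\to0$. Indeed, $\sigma_h(h)=hX+O(h^2)$ and $\sigma_h(nh)=n\,\sigma_h(h)$.
\item For all $p\in S_h(\V)$ and all $r,h>0$,
\[
\dd\big(r^{-k}(T_{p,r}\circ S_h)_\#\cL_\V,\ \cL_\V\big)\le\varpi(\ep),
\]
where $\varpi$ depends only on $\G$ and $k$, and $\varpi(\ep)\to0$ as $\ep\to0$.
\end{enumerate}
To check (S4), normalize $|X|=1$. The measure in question is the image of $\cL_\V$ under a map $tX+y\mapsto\sigma(t)y$. Here $\sigma(0)=0$, and the left invariant velocity of $\sigma$ takes the values $X_\pm$. These maps are uniformly proper, as in (S1). By continuous dependence for ordinary differential equations, on bounded sets they approach the identity as $\ep\to0$, uniformly in all the data.

\begin{proof}[Proof of Theorem~\ref{t:measure}]
We write $|A|$ for the Lebesgue measure of $A\subset\R^k$. We construct compact sets $G_j\subset C_j\subset[0,1]^k$, injective maps $f_j:C_j\to\G$ and radii $r_j\downarrow0$ with the following properties.
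\begin{itemize}
\item $C_j$ is a finite union of disjoint convex polytopes. Each is labeled by a history of the martingale of Lemma~\ref{l:mart} up to time $j$. This defines $M_j(x)$ for $x\in C_j$.
\item On each polytope, $f_j$ is a linear map into $\langle M_j\rangle$, with Jacobian $|M_j|$, followed by a left translation.
\item $|C_j\setminus G_j|\le2^{-j}$. For $x\in G_j$, the measure $(f_j)_\#(\cL^k\llcorner C_j)$ agrees on $B(f_j(x),(j+1)r_j)$ with the left translate of $|M_j(x)|^{-1}\cL_{\langle M_j(x)\rangle}$ by $f_j(x)$.
\end{itemize}
We start from $C_0=[0,1]^k$ and a linear $f_0$. The inductive step consists of three choices, made in this order.

First, on each polytope we insert the map $S_h$ associated with the next step of the martingale between the linear map and the left translation. If the step is trivial, we change nothing. This defines $f_{j+1}$ on $C_j$, and the slabs cut the polytopes into finitely many new labeled polytopes. By (S1) and (S3), for small $h$ the map $f_{j+1}$ is injective. Moreover, for $x\in G_j$, the image measure agrees on $B(f_{j+1}(x),jr_j)$ with a left translate of $|M_j(x)|^{-1}(S_h)_\#\cL_{\langle M_j(x)\rangle}$. By (S4),
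\begin{equation}\label{eq:stage}
\dd\Big(\frac{|M_j(x)|}{r^k}\big(T_{f_{j+1}(x),r}\circ f_{j+1}\big)_\#(\cL^k\llcorner C_j),\ \cL_{\langle M_j(x)\rangle}\Big)\le\varpi(\ep_j)+2^{-j}
\end{equation}
for all $x\in G_j$ and $r\le r_j$. As $h\to0$, the proportions of each old polytope that receive the two new labels tend to the transition probabilities.

Second, we choose a compact set $G_{j+1}$ in the union of the interiors of the new polytopes, with $|C_j\setminus G_{j+1}|\le2^{-j-1}$. We then take $r_{j+1}\le r_j/2$ so small that the balls $B(f_{j+1}(x),(j+3)r_{j+1})$, $x\in G_{j+1}$, meet the image of $C_j$ only in the image of the interior of the polytope containing $x$.

Third, we shrink each new polytope slightly and obtain $C_{j+1}$. The three properties then hold for $j+1$.

On the compact range $x\in G_j$, $r_{j+1}\le r\le r_j$, the estimate \eqref{eq:stage} is stable. It persists, with an additional error $2^{-j}$, under a sufficiently small uniform perturbation of $f_{j+1}$ and the removal from $C_j$ of a set of sufficiently small measure. We make all the choices that follow that of $r_{j+1}$ so small that their total effect stays within these margins. We also arrange that
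\begin{itemize}
\item $C_\infty=\bigcap_jC_j$ has measure at least $1/2$;
\item $f_j$ converges uniformly on $C_\infty$ to a map $f$;
\item the points of $C_j$ with a given label have measure at most twice the probability of that label.
\end{itemize}

Set $\mu=f_\#(\cL^k\llcorner C_\infty)$. Almost every $x\in C_\infty$ belongs to $G_j$ for all large $j$. For such $x$ and $p=f(x)$ we have
\[
\lim_{j\to\infty}\ \sup_{r_{j+1}\le r\le r_j}\dd\Big(\frac{|M_j(x)|}{r^k}(T_{p,r})_\#\mu,\ \cL_{\langle M_j(x)\rangle}\Big)=0 .
\]
Thus $p$ is a flat point, and $K_p$ is the cluster set of $\langle M_j(x)\rangle$. For large $j$ and $r$ in this range, $r^{-k}\mu(B(p,r))$ is comparable to $1/|M_j(x)|$.

The law of the sequence $M_j(x)$ under $\cL^k\llcorner C_\infty$ is at most twice the law of the martingale. So this sequence is eventually constant on a set of measure at most $1/4$, and there the lower density at $f(x)$ is a.e.\ positive. The remaining points of $C_\infty$ have measure at least $1/4$. At almost all of them, Lemma~\ref{l:mart} gives $\Theta_*^k(\mu,p)=0$, $c\le\Theta^{*k}(\mu,p)\le C$ and $K_p=K$.
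\end{proof}

\section{Proof of the main results}\label{main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If (i) holds, then \eqref{eq:IMM} holds a.e.\ by \cite[Theorem~1.1]{IMM}. Singletons are subcritical by Example~\ref{e:cal}, and (ii) follows.

Assume (ii) and set $\mu=\cH^k\llcorner E$. By \cite[2.10.19]{Fed}, the upper density of $\mu$ is positive and finite $\mu$-a.e. Theorems~\ref{t:sub} and~\ref{t:rigid} show that $K_p$ is a singleton for $\mu$-a.e.\ $p$. This is condition \eqref{eq:IMM}, so $E$ is $k$-rectifiable by \cite[Theorem~1.1]{IMM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Let $\mu$ be given by Theorem~\ref{t:measure}, and consider the Borel set
\[
E=\{p\in\G:\ \Theta_*^k(\mu,p)=0,\ c\le\Theta^{*k}(\mu,p)\le C\}.
\]
It has positive $\mu$ measure. By \cite[2.10.19]{Fed}, the measures $\cH^k\llcorner E$ and $\mu\llcorner E$ are bounded by constant multiples of each other. Hence $0<\cH^k(E)<\infty$, and $\cH^k\llcorner E=g\mu$ with $g$ bounded and positive on $E$. Almost every $p\in E$ is both a flat point of $\mu$ and a Lebesgue point of $g$. At such a point, \eqref{eq:flat} shows that $g\mu$ and $\mu$ have the same tangent measures. So a.e.\ $p\in E$ is flat for $\cH^k\llcorner E$, with $K_p=K$.

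Finally, $\cH^k\llcorner E$ has zero lower density at every point of $E$. A $k$-rectifiable Borel set of finite measure has positive lower density a.e., by the convergence of blow-ups in \cite[Theorem~1.1]{IMM}. Therefore $E$ is purely $k$-unrectifiable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
(1) Compact subsets of a subcritical set are subcritical, so sufficiency follows from Theorem~\ref{t:main}. If $K$ is not subcritical, then by Lemma~\ref{l:sub}(2) one of its components is not subcritical. We apply Theorem~\ref{t:sharp}(a) to this component.

(2) If all elements of $\cH(\G,k)$ are rigid, we apply Theorem~\ref{t:main}. Otherwise $\cH(\G,k)$ contains a pencil, and we apply Theorem~\ref{t:sharp}(b).
\end{proof}

\end{document}
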